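\documentclass[a4paper,10pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator*{\osc}{osc}

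\begin{document}

\title[Rotationally invariant degenerate equations]{Gradient regularity for rotationally invariant degenerate elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Lipschitz solutions $u\colon\Omega\to\R$ of
\[
\divv\nabla\F(Du)=f\qquad\text{in }\Omega\subset\R^n,
\]
where $\F(\xi)$ is a convex function of $|\xi|$, for instance of class $C^2$, and $f\in W^{1,q}_{\loc}$ with $q>n/2$. Ellipticity may fail on an arbitrary closed family of concentric spheres. We prove that
\[
u\in C^1(\Omega)
\]
whenever $\F$ is strictly convex, in every dimension. More generally, the stress $\nabla\F(Du)$ is continuous if the origin is the only minimum point of $\F$. This last condition can be dropped when $n\le3$, and an explicit example shows that it cannot be dropped when $n\ge5$. As an application, steady subsonic-sonic potential flows are continuous in every dimension.
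\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

This article concerns Lipschitz solutions of the equation
\begin{equation}\label{pde}
\divv\nabla\F(Du)=f\quad\text{in }\Omega,\qquad\text{where}\quad\F(\xi)=\int_0^{|\xi|}a(s)\dd s .
\end{equation}
Here $\Omega\subset\R^n$ is open, $n\ge2$, and $a$ is non-decreasing. The Hessian of $\F$ has the eigenvalue $a(|\xi|)/|\xi|$ on $\xi^\perp$ and the eigenvalue $a'(|\xi|)$ in the direction of $\xi$. We impose no positive lower bound on $a'$. The equation may therefore degenerate on spheres and shells, and be elliptic again inside them. We ask whether strict convexity of $\F$ forces $u$ to be of class $C^1$ and, more generally, whether the \emph{stress} $\nabla\F(Du)$ is continuous.

Two classical models are of this type. The velocity potential of a steady, irrotational, polytropic gas flow solves \eqref{pde} with $f=0$ and
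\begin{equation}\label{gas}
a(s)=s\varrho(s),\qquad \varrho(s)=\Big(\frac{\gamma+1}{2}-\frac{\gamma-1}{2}s^2\Big)^{\frac1{\gamma-1}},\qquad\gamma>1 .
\end{equation}
One computes $a'(s)=\frac{\gamma+1}{2}\varrho(s)^{2-\gamma}(1-s^2)$. A flow with $|Du|\le1$ is called \emph{subsonic-sonic}. For such flows the equation degenerates on the whole boundary of the set of admissible gradients. The second model is the relaxed problem of mixing two materials optimally \cite{Casado,GKR}. There,
\begin{equation}\label{design}
a(s)=\max\big\{c_1s,\min\{c_2s,1\}\big\},\qquad 0<c_1<c_2 ,
\end{equation}
and the equation degenerates on a shell. Every function of one variable with slope in $[1/c_2,1/c_1]$ then solves the homogeneous equation. In this case one can expect continuity of the stress, but not of the gradient.

\subsection{Literature overview}
If $sa'(s)/a(s)$ lies between two positive constants, the gradient is H\"older continuous, as for the $p$-Laplacian \cite{Lieberman}. Whether strict convexity alone makes Lipschitz minimizers $C^1$ is the degenerate form of Hilbert's nineteenth problem; see the survey \cite{MooneySurvey}. In the plane, De Silva and Savin \cite{DS} gave a positive answer for large classes of integrands. Further planar results, including continuity of the stress, are due to Lledos \cite{Lledos}, Lacombe \cite{Lacombe}, and Lamy and Tione \cite{LT}.

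Much less is known in higher dimensions. Mooney \cite{Mooney} constructed a strictly convex integrand on $\R^4$, not rotationally invariant, with a singular Lipschitz minimizer. He also proved $C^1$-regularity when the degeneracy set is finite and lies in a two-dimensional plane; see \cite{Lledos} for other subsets of such a plane. A second group of results treats widely degenerate equations, which are elliptic outside a bounded convex set $E$. There, $\mathcal K(Du)$ is continuous for each continuous $\mathcal K$ that vanishes on $E$. This is due to Santambrogio and Vespri \cite{SV} in the plane and to Colombo and Figalli \cite{CF} in all dimensions. Systems were treated in \cite{BDGP}, and general parabolic equations by Strunk \cite{Strunk}. These theorems give no information on gradients inside the convex hull of the degeneracy set. For \eqref{pde}, that hull is the ball bounded by the outermost degenerate sphere.

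Subsonic-sonic flows have been constructed as bounded weak solutions by compensated compactness, in the plane \cite{CDSW} and in higher dimensions \cite{HWW}. Regular planar flows in nozzles were obtained in \cite{WX}. For \eqref{design}, the stress is known to belong to $W^{1,2}_{\loc}$, see \cite{CM,Casado}.

\subsection{Structure conditions}
We assume that $a\colon[0,\infty)\to[0,\infty)$ satisfies
\begin{equation}\label{structure}
\begin{cases}
a\text{ is non-decreasing and }a(0)=0,\\
a\text{ is locally Lipschitz continuous on }[0,\infty),\\
\text{each interval on which $a$ is not constant has an open subinterval with }\operatorname{ess\,inf}a'>0.
\end{cases}
\end{equation}
The third condition is automatic if $a$ is piecewise $C^1$. Thus, up to an additive constant, \emph{every} convex, rotationally invariant $\F\in C^2(\R^n)$ is admissible, and so is \eqref{design}. The zero set of $a'$ may contain intervals or Cantor sets, and $a'$ may vanish at any rate. In the positive results we also assume that
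\begin{equation}\label{positive}
a(s)>0\ \text{ for all }s>0,\qquad\text{or}\qquad n\le3 .
\end{equation}

\subsection{Definition of weak solution}

\begin{definition}
Let $f\in L^1_{\loc}(\Omega)$. A function $u\in W^{1,\infty}_{\loc}(\Omega)$ is a weak solution of \eqref{pde} if
\[
\int_\Omega\langle\nabla\F(Du),D\psi\rangle\dx=-\int_\Omega f\psi\dx\qquad\text{for all }\psi\in C_0^\infty(\Omega).
\]
\end{definition}

As in \cite{CF,Mooney,Strunk}, Lipschitz continuity is part of the definition, because nothing is assumed about the growth of $\F$.

\subsection{Main results}

\begin{theorem}\label{main}
Let $n\ge2$, assume \eqref{structure} and \eqref{positive}, and let $f\in W^{1,q}_{\loc}(\Omega)$ with $q>\frac n2$. Then every weak solution $u$ of \eqref{pde} satisfies
\[
\nabla\F(Du)\in C^0(\Omega,\R^n).
\]
If $B_{2R}(x_0)\Subset\Omega$, the modulus of continuity on $B_R(x_0)$ depends only on $n,a,q,R$ and on upper bounds for $\|Du\|_{L^\infty(B_{2R}(x_0))}$ and $\|f\|_{W^{1,q}(B_{2R}(x_0))}$.
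\end{theorem}

\begin{corollary}\label{corC1}
Let $n\ge2$, assume \eqref{structure}, and let $f$ be as above. If $\F$ is strictly convex, then every weak solution of \eqref{pde} belongs to $C^1(\Omega)$.
\end{corollary}

We deduce Theorem~\ref{main} from a Liouville theorem.

\begin{theorem}\label{liouville}
Assume \eqref{structure} and \eqref{positive}. If $u$ is a globally Lipschitz weak solution of \eqref{pde} in $\R^n$ with $f=0$, then $\nabla\F(Du)$ is constant.
\end{theorem}

\begin{corollary}\label{corgas}
Let $n\ge2$ and let $\varrho$ be as in \eqref{gas}. Suppose that $U\colon\Omega\to\R^n$ is measurable, $|U|\le1$, and
\[
\curl U=0,\qquad\divv\big(\varrho(|U|)U\big)=0
\]
in the sense of distributions. Then $U$ is continuous. If $\Omega=\R^n$, then $U$ is constant.
\end{corollary}

Condition \eqref{positive} cannot be removed.

\begin{theorem}\label{example}
Let $n\ge5$. There are $M>1$ and $a\in C^1([0,\infty))$, with $a=0$ on $[0,1]$ and $a'>0$ on $(1,\infty)\setminus\{M\}$, such that \eqref{pde} with $f=0$ has a one-homogeneous Lipschitz solution in $\R^n$ whose stress is discontinuous at the origin.
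\end{theorem}

\subsection{Strategy of the proof}
We start from the mechanism used by Strunk \cite{Strunk}, which builds on \cite{CF,DiBenedetto,KM}. A truncated directional derivative $(\partial_eu-k)_+$ is a sub-solution of the differentiated equation, and it involves the coefficients only at gradients in the half-space $\{\langle\xi,e\rangle>k\}$. One then distinguishes cases according to the measure of the set where $\partial_eu$ is close to its supremum. In \cite{Strunk} the half-space avoids the degeneracy set. This cannot be arranged here, and we use the mechanism in two other ways.

First, we show that a stress which is close to a constant in measure is uniformly close to it. We take from \cite[Section~5]{Strunk} the idea of running De Giorgi's iteration inside a window of levels where the equation is elliptic. Our levels are truncated convex cones. Their flat faces lie in a thin elliptic shell. Their other faces are conical or spherical, and remain separated after applying $\nabla\F$, however small $a'$ is.

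Second, we take a compact, dilation invariant family of entire solutions, and an exposed point $P$ of the convex hull of all their gradients, with $\nabla\F(P)\ne0$. A suitable truncation is supported where the gradient is close to $P$, and there the equation still diffuses along $P^\perp$. If the support keeps a positive measure as the level rises, Moser's logarithmic estimate \cite{Moser} applies. If it becomes thin, we normalize high powers of the truncation and pass to a limit measure. Thinness allows us to remove the flux across $P^\perp$, and the limit is logarithmically subharmonic along $P^\perp$. In both cases some member of the family has stress $\nabla\F(P)$ on the whole hyperplane $P^\perp$.

If the family is minimal in the sense of topological dynamics, then every member has this property, for all such $P$ at once. But a $W^{1,2}$-function cannot take different constant values on two hyperplanes that meet. This forces the stress to be constant.

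\subsection{Novelties and significance}
The contribution of this article lies in dimensions $n\ge3$. To our knowledge, Corollary~\ref{corC1} was open there even for smooth integrands that degenerate on a single sphere, and continuity was not known for either of the models \eqref{gas} and \eqref{design}. In contrast to \cite{CF,Strunk}, we obtain regularity inside the convex hull of the degeneracy set. In contrast to \cite{Lledos,Mooney}, that set may have dimension $n-1$ or $n$. Theorem~\ref{example} shows that the conclusion of \cite{CF,Strunk} can fail if ellipticity is lost on just one sphere outside $E$.

Three points remain open. Our modulus of continuity is not explicit. We do not treat integrands whose Hessian is locally unbounded. Finally, if $a$ vanishes near the origin, we do not decide the case $n=4$.

\subsection{Plan of the paper}
Section~\ref{sec:prelim} collects notation and elementary lemmas. In Section~\ref{sec:proof} we state Propositions~\ref{flat} and~\ref{plane} and derive the positive results from them. Section~\ref{sec:diff} contains the energy estimates and relies only on Section~\ref{sec:prelim}. The two propositions are proved in Sections~\ref{sec:flat} and~\ref{sec:plane}, and Theorem~\ref{example} in Section~\ref{sec:example}.

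\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and setting}
We write $\xi=(\xi',\xi_n)\in\R^{n-1}\times\R$. The symbols $D'$, $\Delta'$ and $B'_R$ refer to the first $n-1$ variables. Balls without a specified center are centered at the origin. We set $\h\coloneqq\nabla\F$, so that $\h(\xi)=a(|\xi|)\xi/|\xi|$. The stress of the solution under consideration is denoted by $\sigma$.

All solutions in Sections~\ref{sec:proof}--\ref{sec:plane} are $L$-Lipschitz for a fixed $L>0$. We may therefore replace $a(s)$ by $a(L)+s-L$ for $s\ge L$. This preserves \eqref{structure} and \eqref{positive}. From now on, $a$ is unbounded and $\Lambda$-Lipschitz for some $\Lambda\ge1$. Then $0\le\nabla^2\F\le\Lambda I$ almost everywhere, and hence
\begin{equation}\label{cocoercive}
|\h(\tilde\xi)-\h(\xi)|^2\le\Lambda\langle\h(\tilde\xi)-\h(\xi),\tilde\xi-\xi\rangle .
\end{equation}
Indeed, after mollification, $\h(\tilde\xi)-\h(\xi)=B(\tilde\xi-\xi)$ with a symmetric matrix $0\le B\le\Lambda I$. Moreover, let $\xi=s\nu$ and $\tilde\xi=\tilde s\tilde\nu$ with unit vectors $\nu,\tilde\nu$ and $s,\tilde s\ge0$. Expanding the product gives
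\begin{equation}\label{polar}
\langle\h(\tilde\xi)-\h(\xi),\tilde\xi-\xi\rangle
=\big(a(\tilde s)-a(s)\big)(\tilde s-s)+\tfrac12\big(a(\tilde s)s+a(s)\tilde s\big)|\tilde\nu-\nu|^2 .
\end{equation}

\subsection{Convex sets}
Let $K\subset\R^n$ be non-empty, compact and convex. A point $P\in K$ is \emph{exposed} if it is the only maximum point of $\langle\cdot,e\rangle$ on $K$, for some unit vector $e$. By compactness, the caps $\{\xi\in K:\langle\xi,e\rangle>\langle P,e\rangle-\eps\}$ then shrink to $P$ as $\eps\downarrow0$. By Straszewicz's theorem, $K$ is the closed convex hull of its exposed points \cite[\S18]{Rockafellar}.

The next lemma provides the levels for De Giorgi's iteration. It is the only place where the third condition in \eqref{structure} is used.

\begin{lemma}\label{levels}
Let $\bar\sigma\in\R^n$ and $\delta>0$. There is a Lipschitz function $\Theta\colon\R^n\to[0,2]$ such that
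\begin{enumerate}
\item[(i)] $\Theta(\bar\sigma)=0$, and $\Theta(z)\le1$ implies $|z-\bar\sigma|\le\delta$;
\item[(ii)] for every $t\in[0,1]$, the set $\cC_t\coloneqq\{\xi:\Theta(\h(\xi))\le t\}$ is non-empty, compact and convex.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\bar\sigma=0$, take $\Theta(z)=\min\{2,|z|/\delta\}$. Otherwise we may assume that $\bar\sigma=\rho e_n$ and $\delta\le\rho$. By \eqref{structure}, there is an interval $I=[s_0,s_0+3d]$ with $s_0,d>0$ on which $\rho-\frac\delta2\le a\le\rho$ and $\operatorname{ess\,inf}a'>0$. Let $\ell$ be the inverse of $a|_I$, extended by constants to a Lipschitz function on $\R$. Then $\ell(a(s))$ is the point of $I$ nearest to $s$. Choose $\kappa\in(0,1)$ with
\[
(1-\kappa)(s_0+3d)\ge s_0+2d,\qquad\rho\sqrt{2\kappa}\le\tfrac\delta2 .
\]
Set $\Theta(0)=2$. For $z\neq0$ and $\nu=z/|z|$, set
\[
\Theta(z)\coloneqq\min\Big\{2,\ \max\Big\{\frac{2(|z|-\rho)}{\delta},\ \frac{1-\nu_n}{\kappa},\ \frac{s_0+2d-\ell(|z|)\nu_n}{d}\Big\}\Big\}.
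\]
We have $\Theta(z)=2$ for $|z|\le a(s_0)$, so $\Theta$ is Lipschitz. Also $\Theta(\bar\sigma)=0$. If $\Theta(z)\le1$, then $\big||z|-\rho\big|\le\frac\delta2$ and $|\nu-e_n|\le\sqrt{2\kappa}$. This proves (i). For (ii) we claim that
\[
\cC_t=\big\{a(|\xi|)\le\rho+\tfrac{t\delta}{2}\big\}\cap\big\{\xi_n\ge(1-\kappa t)|\xi|\big\}\cap\big\{\xi_n\ge s_0+(2-t)d\big\}.
\]
Let $\xi\ne0$ lie in the second set. We must compare the third condition with the inequality $\ell(a(|\xi|))\xi_n/|\xi|\ge s_0+(2-t)d$. The two coincide if $|\xi|\in I$. Both fail if $|\xi|<s_0$, and both hold if $|\xi|>s_0+3d$. This proves the claim. Thus $\cC_t$ is the intersection of a closed ball, a closed convex cone and a closed half-space. It contains the non-empty set $\h^{-1}(\bar\sigma)$.
\end{proof}

\subsection{Auxiliary material}
The first lemma is \cite[Chapter~I, Lemma~4.1]{DiBenedetto}.

\begin{lemma}\label{geometric}
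Let $Y_j\ge0$ satisfy $Y_{j+1}\le Cb^jY_j^{1+\kappa}$ with $C,b>1$ and $\kappa>0$. If $Y_0\le C^{-1/\kappa}b^{-1/\kappa^2}$, then $Y_j\to0$.
\end{lemma}

A function $w\in W^{1,2}_{\loc}(\R^n)$ has a trace on every hyperplane, and the trace operator is weakly continuous. We use the representative that is absolutely continuous on almost every line parallel to $e_n$. Its values on $\{x_n=t\}$ give the trace, and
\begin{equation}\label{trace}
\int_{B_R'}\osc_{[t-\tau,t+\tau]}w(x',\cdot)\dx'\le\big(2\tau|B_R'|\big)^{\frac12}\|Dw\|_{L^2(B_R'\times(t-\tau,t+\tau))}.
\end{equation}

\begin{lemma}\label{crossing}
If $w\in W^{1,2}_{\loc}(\R^n,\R^n)$ has constant traces $c_1$ and $c_2$ on two hyperplanes through the origin, then $c_1=c_2$.
\end{lemma}

\begin{proof}
We may assume that the hyperplanes differ. Use cylindrical coordinates $(z,r,\theta)$ around their intersection, with $z\in\R^{n-2}$. For almost every $(z,r)$,
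\[
\frac{|c_1-c_2|^2}{r}\le\frac{2\pi}{r}\int_0^{2\pi}|\partial_\theta w|^2\dd\theta\le2\pi\int_0^{2\pi}|Dw|^2\,r\dd\theta .
\]
The right-hand side is integrable over $\{|z|<1,\ 0<r<1\}$, whereas $1/r$ is not.
\end{proof}

The last lemma rests on a classical criterion for logarithmic subharmonicity, due to Montel and Rad\'o \cite{Rado}.

\begin{lemma}\label{logsub}
Let $\Phi\in L^1_{\loc}(\R^{k})$ be non-negative and not zero almost everywhere. Suppose that
\[
\Delta\Phi-2\langle Y,D\Phi\rangle+|Y|^2\Phi\ge0
\]
in the sense of distributions, for every $Y\in\R^k$. Then $\Phi>0$ almost everywhere.
\end{lemma}

\begin{proof}
Let $\Phi_\eps$ be the sum of $\eps$ and the mollification of $\Phi$ at scale $\eps$. It satisfies the same inequalities pointwise. Choosing $Y=D\Phi_\eps/\Phi_\eps$ at a given point shows that $\Delta\log\Phi_\eps\ge0$. Let $z$ be a Lebesgue point with $\Phi(z)>0$. For every ball $B$ centered at $z$, the mean value inequality gives
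\[
\int_B(\log\Phi_\eps)_-\dx\le\int_B\Phi_\eps\dx-|B|\log\Phi_\eps(z).
\]
The right-hand side stays bounded as $\eps\downarrow0$. By Fatou's lemma, $(\log\Phi)_-\in L^1(B)$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:proof}

\subsection{Families of entire solutions}
Let $\cS$ be the set of $L$-Lipschitz weak solutions $v$ of $\divv\h(Dv)=0$ in $\R^n$ with $v(0)=0$. We equip $\cS$ with the topology of locally uniform convergence.

\begin{lemma}\label{compact}
Let $u_j$ be $L$-Lipschitz weak solutions of \eqref{pde} in $B_{R_j}$ with data $f_j$. Suppose that $u_j(0)=0$, $R_j\to\infty$ and $f_j\to0$ in $W^{1,1}_{\loc}(\R^n)$. Then a subsequence converges locally uniformly to some $v\in\cS$. Along it, $\h(Du_j)\to\h(Dv)$ weakly in $W^{1,2}_{\loc}$ and strongly in $L^2_{\loc}$. In particular, $\cS$ is compact.
\end{lemma}

\begin{proof}
By estimate \eqref{h1} below, the stresses $\sigma_j=\h(Du_j)$ are bounded in $W^{1,2}_{\loc}$. Along a subsequence, $u_j\to v$ locally uniformly, $Du_j\rightharpoonup Dv$ in $L^2_{\loc}$, and $\sigma_j$ converges strongly in $L^2_{\loc}$. By \eqref{cocoercive},
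\[
\int_{B_R}|\sigma_j-\h(Dv)|^2\dx\le\Lambda\int_{B_R}\langle\sigma_j-\h(Dv),Du_j-Dv\rangle\dx\to0 .
\]
This identifies the limit of $\sigma_j$ and shows that $v\in\cS$.
\end{proof}

The dilations $v\mapsto v_r\coloneqq r^{-1}v(r\,\cdot)$, $r>0$, act continuously on $\cS$. We call $\V\subset\cS$ \emph{invariant} if it is non-empty, closed and preserved by all dilations. We call it \emph{minimal} if, in addition, it has no proper invariant subset. By compactness and Zorn's lemma, each invariant set contains a minimal one. We denote by $K(\V)\subset\overline B_L$ the closed convex hull of the union of the essential ranges of $Dv$, $v\in\V$.

\subsection{The two main propositions}
Neither of the following results requires \eqref{positive}. The first turns closeness in measure into uniform closeness.

\begin{proposition}\label{flat}
Let $q>\frac n2$, $\bar\sigma\in\R^n$ and $\delta>0$. There is $\eps=\eps(n,a,q,L,\bar\sigma,\delta)>0$ with the following property. If $u$ is an $L$-Lipschitz weak solution of \eqref{pde} in $B_1$ with
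\[
\|Df\|_{L^q(B_1)}\le1,\qquad\int_{B_1}|\h(Du)-\bar\sigma|\dx\le\eps ,
\]
then $|\h(Du)-\bar\sigma|\le\delta$ almost everywhere in $B_{1/2}$.
\end{proposition}

The second one takes the place of the strong maximum principle for $\partial_ev$.

\begin{proposition}\label{plane}
Let $\V\subset\cS$ be invariant, and let $P$ be an exposed point of $K(\V)$ with $\h(P)\ne0$. Then there is $v\in\V$ such that the trace of $\h(Dv)$ on $P^\perp$ is identically $\h(P)$.
\end{proposition}

Their proofs are given in Sections~\ref{sec:flat} and~\ref{sec:plane}. We now draw the consequences.

\begin{lemma}\label{minimal}
Assume \eqref{positive}. Every element of a minimal set $\V\subset\cS$ has constant stress.
\end{lemma}

\begin{proof}
Put $K=K(\V)$. If $\h$ vanishes at all exposed points of $K$, then $K$ lies in the closed convex set $\{\h=0\}$, and we are done.

Let $P$ be an exposed point with $\h(P)\ne0$. Consider those $v\in\V$ whose stress has trace $\h(P)$ on $P^\perp$. This set is preserved by dilations. It is closed by Lemma~\ref{compact} and non-empty by Proposition~\ref{plane}. By minimality, it equals $\V$. Lemma~\ref{crossing} now shows that $\h(P)$ is the same vector for all such $P$. After a rotation, this vector is $\rho e_n$ with $\rho>0$. Thus
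\begin{equation}\label{exposed}
\h(P)\in\{0,\rho e_n\}\qquad\text{for every exposed point $P$ of $K$}.
\end{equation}
Fix $v\in\V$ and let $\sigma=\h(Dv)$.

\emph{Case 1: $a>0$ on $(0,\infty)$.} By \eqref{exposed}, $K\subset\R e_n$. Hence $v$ depends only on $x_n$ and $\sigma=\sigma_n(x_n)e_n$. Since $\divv\sigma=0$, the stress is constant.

\emph{Case 2: $n\le3$.} We use a rigidity argument for divergence-free fields, of the type studied in \cite{LS}. By \eqref{exposed}, $K$ lies in the closed ball $\{|\h|\le\rho\}$, so $|\sigma|\le\rho$. The field $Z=\rho e_n-\sigma$ therefore satisfies $|Z|^2\le2\rho Z_n$. It is divergence-free and has zero trace on $\{x_n=0\}$. Let $T>0$, let $\eta\in C_0^\infty(\R^{n-1})$, and let $S$ be one of the slabs $\{0<\pm x_n<T\}$. Testing with $\eta(x')^2(T-|x_n|)$ on $S$ gives
\[
\int_S\eta^2|Z|^2\dx\le2\rho\int_S\eta^2Z_n\dx\le4\rho T\int_S|\eta||Z||D'\eta|\dx .
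\]
Hence
\[
\int_S\eta^2|Z|^2\dx\le16\rho^2T^3\int_{\R^{n-1}}|D'\eta|^2\dx' .
\]
Since $n-1\le2$, we can let $\eta\to1$ locally while the last integral tends to zero. As $T$ is arbitrary, $Z=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{liouville}]
We may assume that $u\in\cS$. The set of all limits of $u_{r_j}$ along sequences $r_j\to\infty$ is invariant, and so it contains a minimal set. By Lemmas~\ref{minimal} and~\ref{compact}, there are $r_j\to\infty$ and $\bar\sigma\in\R^n$ with $\h(Du_{r_j})\to\bar\sigma$ in $L^2(B_1)$. Given $\delta>0$, Proposition~\ref{flat} yields $|\h(Du)-\bar\sigma|\le\delta$ almost everywhere in $B_{r_j/2}$ for all large $j$. Hence $\h(Du)=\bar\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $R,L,N>0$, and consider all $L$-Lipschitz solutions in $B_{2R}$ with $\|f\|_{W^{1,q}(B_{2R})}\le N$. It suffices to show that the essential oscillation of the stress on $B_r(y)$ tends to zero as $r\downarrow0$, uniformly over these solutions and over $y\in B_R$.

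Suppose not. Then there are $\delta>0$, such solutions $u_j$ with data $f_j$, points $y_j\in B_R$ and radii $r_j\to0$, for which the essential oscillation of $\h(Du_j)$ on $B_{r_j/2}(y_j)$ exceeds $2\delta$. The functions
\[
\tilde u_j(x)=\frac{u_j(y_j+r_jx)-u_j(y_j)}{r_j}
\]
solve \eqref{pde} in $B_{R/r_j}$ with data $\tilde f_j(x)=r_jf_j(y_j+r_jx)$. Since $q>\frac n2$, the space $W^{1,q}(B_{2R})$ embeds into $L^p(B_{2R})$ for some $p>n$. Therefore
\[
\|\tilde f_j\|_{L^p(B_{R/r_j})}\le CNr_j^{1-\frac np}\to0,\qquad\|D\tilde f_j\|_{L^q(B_{R/r_j})}\le Nr_j^{2-\frac nq}\to0 .
\]
By Lemma~\ref{compact} and Theorem~\ref{liouville}, a subsequence of $\h(D\tilde u_j)$ converges in $L^2(B_1)$ to a constant $\bar\sigma$. Proposition~\ref{flat} then gives $|\h(D\tilde u_j)-\bar\sigma|\le\delta$ in $B_{1/2}$ for large $j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{corC1} and~\ref{corgas}]
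If $\F$ is strictly convex, then \eqref{positive} holds and $\h$ is injective. Its restriction to any closed ball has a continuous inverse. Thus Corollary~\ref{corC1} follows from Theorem~\ref{main}.

In Corollary~\ref{corgas} we have $U=Du$ locally, and globally if $\Omega=\R^n$. Define $a$ by \eqref{gas} on $[0,1]$, and by $a(s)=s$ for $s\ge1$. Then $a$ is strictly increasing and piecewise $C^1$, so Corollary~\ref{corC1} and Theorem~\ref{liouville} apply.
\end{proof}

\section{Differentiating the equation}\label{sec:diff}

Solutions need not have weak second derivatives. We therefore express everything through derivatives of $\sigma$. In this section, $u$ is an $L$-Lipschitz weak solution of \eqref{pde} in a ball $B$, with $f\in W^{1,1}(B)$, and $e$ is a unit vector. The functions $\psi$ and $\eta$ are Lipschitz with compact support in $B$. Estimate \eqref{h1} is well known, see \cite{CM}.

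\begin{lemma}\label{energy}
We have $\sigma\in W^{1,2}_{\loc}(B,\R^n)$ and
\begin{equation}\label{h1}
\int|D\sigma|^2\eta^2\dx\le C(n,\Lambda,L)\int\big(|D\eta|^2+|Df|\eta^2\big)\dx .
\end{equation}
Let $G\in C^1(\R)$ be non-decreasing, and let $\psi\ge0$. Then
\begin{equation}\label{subsol}
\int\big(G'(\partial_eu)\,\cE\psi+G(\partial_eu)\langle\partial_e\sigma,D\psi\rangle\big)\dx\le-\int G(\partial_eu)\,\psi\,\partial_ef\dx ,
\end{equation}
where
\[
\cE\coloneqq\max\bigg\{\frac{|\partial_e\sigma|^2}{\Lambda},\ \frac{|Du|}{|\sigma|}\Big|\Big(I-\frac{\sigma\otimes\sigma}{|\sigma|^2}\Big)\partial_e\sigma\Big|^2\bigg\}
\]
and the second entry is omitted where $\sigma=0$. If, in addition, $G\ge0$ and $G'>0$ on $\{G>0\}$, then
\begin{equation}\label{cacc}
\int G'(\partial_eu)|\partial_e\sigma|^2\eta^2\dx\le C(\Lambda)\int\Big(\frac{G^2}{G'}(\partial_eu)|D\eta|^2+G(\partial_eu)|Df|\eta^2\Big)\dx ,
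\end{equation}
with the convention that $G^2/G'=0$ where $G=0$.
\end{lemma}

\begin{proof}
Write $\Delta_hw=(w(\cdot+he)-w)/h$ for $h>0$. We test $\divv\Delta_h\sigma=\Delta_hf$ with $G(\Delta_hu)\psi$ and obtain
\begin{equation}\label{quotient}
\int\big(G'(\Delta_hu)\langle\Delta_h\sigma,\Delta_hDu\rangle\psi+G(\Delta_hu)\langle\Delta_h\sigma,D\psi\rangle\big)\dx=-\int G(\Delta_hu)\psi\,\Delta_hf\dx .
\end{equation}
First take $G(s)=s$ and $\psi=\eta^2$. By \eqref{cocoercive}, the bound $|\Delta_hu|\le L$ and Young's inequality, this gives $\sigma\in W^{1,2}_{\loc}$ and \eqref{h1}.

Consequently, as $h\downarrow0$,
\begin{equation}\label{conv}
\Delta_h\sigma\to\partial_e\sigma,\qquad\Delta_hu\to\partial_eu,\qquad Du(\cdot+he)\to Du
\end{equation}
in $L^2_{\loc}$, and almost everywhere along a sequence. Along this sequence,
\[
\liminf\,\langle\Delta_h\sigma,\Delta_hDu\rangle\ge\cE\qquad\text{almost everywhere}.
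\]
For the first entry of $\cE$ this follows from \eqref{cocoercive}. For the second it follows from \eqref{polar}, because $Du/|Du|=\sigma/|\sigma|$ where $\sigma\ne0$. Fatou's lemma in \eqref{quotient} now gives \eqref{subsol}. Finally, \eqref{cacc} follows from \eqref{subsol} with $\psi=\eta^2$ and Young's inequality.
\end{proof}

Integrating over all directions gives control of the full derivative of $\sigma$.

\begin{lemma}\label{convexcacc}
Let $\cC\subset\overline B_{L'}$ be non-empty, compact and convex, and let $d\in(0,1]$. Then
\[
\int_{\{\dist(Du,\cC)\ge d\}}|D\sigma|^2\eta^2\dx\le\frac{C(n,\Lambda,L,L')}{d^{n+2}}\int_{\{Du\notin\cC\}}\big(|D\eta|^2+|Df|\eta^2\big)\dx .
\]
\end{lemma}

\begin{proof}
Let $k(e)=\max_{\xi\in\cC}\langle\xi,e\rangle$. With $G(s)=(s-k(e))_+^2$, inequality \eqref{cacc} gives
\[
\int\big(\partial_eu-k(e)\big)_+|D\sigma\,e|^2\eta^2\dx\le C\int_{\{Du\notin\cC\}}\big(|D\eta|^2+|Df|\eta^2\big)\dx .
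\]
We integrate this over $e\in S^{n-1}$. If $\dist(Du(x),\cC)\ge d$, then $\partial_eu(x)-k(e)\ge d$ for some $e$. This expression is $(L+L')$-Lipschitz in $e$, so it is at least $d/2$ on a spherical cap of radius $cd$. The integral of $|D\sigma(x)e|^2$ over such a cap is at least $c\,d^{n+1}|D\sigma(x)|^2$.
\end{proof}

We also need to differentiate functions of $\partial_eu$ along the level sets of $u$. For this purpose we introduce the $\R^{n-1}$-valued expressions
\begin{equation}\label{Xb}
X\psi\coloneqq\partial_nu\,D'\psi-\partial_n\psi\,D'u,\qquad
b\coloneqq\frac{|Du|^2}{|\sigma|^2}\big(\sigma_n\,\partial_e\sigma'-\sigma'\,\partial_e\sigma_n\big),
\end{equation}
with $b=0$ where $\sigma=0$. Note that $Xu=0$. Formally, $b=X\partial_eu$.

\begin{lemma}\label{chain}
Let $W\in C^1(\R)$ vanish on $(-\infty,k]$, and suppose that $|\sigma|\ge\frac12$ almost everywhere on $\{\partial_eu>k\}$. Then
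\begin{equation}\label{chainrule}
\int W(\partial_eu)\,X\psi\dx=-\int W'(\partial_eu)\,b\,\psi\dx .
\end{equation}
\end{lemma}

\begin{proof}
We have $\int X\Psi\dx=0$ for $\Psi\in C_0^\infty(B)$ by integration by parts, and hence for all compactly supported $\Psi\in W^{1,1}(B)$. Let $\chi$ be smooth, with $\chi(z)=0$ for $|z|\le\frac14$ and $\chi(z)=1$ for $|z|\ge\frac13$. Choosing $\Psi=W(\Delta_hu)\chi(\sigma)\psi$, we find
\begin{equation}\label{chainh}
\int W(\Delta_hu)\,X\big(\chi(\sigma)\psi\big)\dx=-\int W'(\Delta_hu)\,(X\Delta_hu)\,\chi(\sigma)\psi\dx .
\end{equation}
Let a tilde denote translation by $he$. Then $X\Delta_hu=h^{-1}X\tilde u$. Where $\sigma$ and $\tilde\sigma$ are both non-zero, it follows that
\[
X\Delta_hu=\frac{|Du||D\tilde u|}{|\sigma||\tilde\sigma|}\big(\sigma_n\Delta_h\sigma'-\sigma'\Delta_h\sigma_n\big).
\]
On $\{|\sigma|\ge\frac14\}$ we have $|X\Delta_hu|\le C|\Delta_h\sigma|$. If $|\tilde\sigma|\ge\frac18$, this follows from the last formula. Otherwise $|\Delta_h\sigma|\ge\frac1{8h}$, while $|X\Delta_hu|\le2L^2/h$. By \eqref{conv} and Vitali's theorem, we may pass to the limit in \eqref{chainh}. This gives \eqref{chainrule}, because $\chi(\sigma)=1$ and $D[\chi(\sigma)]=0$ almost everywhere on $\{\partial_eu>k\}$.
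\end{proof}

\section{The flat regime}\label{sec:flat}

\begin{proof}[Proof of Proposition~\ref{flat}]
Let $\Theta$ and $\cC_t$ be as in Lemma~\ref{levels}, and put $w=\Theta(\sigma)$. Then $0\le w\le2$ and $|Dw|\le\Lip(\Theta)|D\sigma|$. Constants below depend only on $n,a,q,L,\bar\sigma,\delta$.

Let $0\le t<\tau\le1$. If $w(x)>\tau$ and $\xi\in\cC_t$, then
\[
\tau-t\le\Theta(\h(Du(x)))-\Theta(\h(\xi))\le\Lambda\Lip(\Theta)\,|Du(x)-\xi| .
\]
Moreover, $\{Du\notin\cC_t\}=\{w>t\}$ and $\cC_t\subset\cC_1$. Hence Lemma~\ref{convexcacc} yields
\begin{equation}\label{DG}
\int_{\{w>\tau\}}|Dw|^2\eta^2\dx\le\frac{C}{(\tau-t)^{n+2}}\int_{\{w>t\}}\big(|D\eta|^2+|Df|\eta^2\big)\dx .
\end{equation}
For $j\ge0$ set
\[
r_j=\tfrac12+2^{-j-1},\qquad t_j=1-2^{-j-1},\qquad\tau_j=\tfrac12(t_j+t_{j+1}),\qquad Y_j=|B_{r_j}\cap\{w>t_j\}| .
\]
Choose $\eta_j\in C_0^\infty(B_{r_j},[0,1])$ with $\eta_j=1$ on $B_{r_{j+1}}$ and $|D\eta_j|\le C2^j$. The Sobolev inequality in $W^{1,1}$, H\"older's inequality and \eqref{DG} give
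\begin{align*}
2^{-j-3}Y_{j+1}&\le\int\eta_j(w-\tau_j)_+\dx\le CY_j^{\frac1n}\int\big|D[\eta_j(w-\tau_j)_+]\big|\dx\\
&\le CY_j^{\frac1n}\Big(2^jY_j+2^{\frac{(n+2)j}2}Y_j^{\frac12}\big(4^jY_j+Y_j^{1-\frac1q}\big)^{\frac12}\Big).
\end{align*}
Since $Y_j\le|B_1|$, we obtain
\[
Y_{j+1}\le C\,2^{(n+3)j}\,Y_j^{1+\frac1n-\frac1{2q}} .
\]
The exponent exceeds one because $q>\frac n2$. Furthermore, $\Theta(\bar\sigma)=0$ implies $Y_0\le2\Lip(\Theta)\eps$. If $\eps$ is small, Lemma~\ref{geometric} shows that $w\le1$ almost everywhere in $B_{1/2}$. The claim follows from Lemma~\ref{levels}\,(i).
\end{proof}

\section{The thick and the thin regime}\label{sec:plane}

In this section we prove Proposition~\ref{plane}. We rotate coordinates, divide all solutions by $|P|$, and replace $a(s)$ by $a(|P|s)/a(|P|)$. This changes the values of $L$ and $\Lambda$, and allows us to assume that
\[
P=\h(P)=e_n .
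\]
Let $e$ be a unit vector exposing $P$, and put $m=\langle P,e\rangle$. Then $\partial_ev\le m$ for all $v\in\V$. We define
\[
A_\eps(v)\coloneqq\{\partial_ev>m-\eps\},\qquad\vartheta(\eps)\coloneqq\sup_{v\in\V}|A_\eps(v)\cap B_1|,\qquad\vartheta_0\coloneqq\lim_{\eps\downarrow0}\vartheta(\eps).
\]
The limit exists by monotonicity. By dilation invariance, $|A_\eps(v)\cap B_R|\le R^n\vartheta(\eps)$ for all $v\in\V$ and $R>0$. Since $P\in K(\V)$, it follows that $\vartheta(\eps)>0$ for all $\eps>0$. We speak of the \emph{thick regime} if $\vartheta_0>0$, and of the \emph{thin regime} if $\vartheta_0=0$.

In each regime we shall choose $\eps_j\downarrow0$ and $v_j\in\V$. We write $A_j=A_{\eps_j}(v_j)$, and let $\sigma_j,X_j,b_j,\cE_j$ be the quantities of Section~\ref{sec:diff} for $u=v_j$. As $P$ is exposed, $Dv_j-e_n$ and $\sigma_j-e_n$ tend to zero uniformly on $A_j$, up to null sets. Hence, almost everywhere on $A_j$,
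\begin{equation}\label{cap}
\begin{gathered}
|X_j\psi-D'\psi|\le o(1)|D\psi|,\qquad|b_j-\partial_e\sigma_j'|\le o(1)|\partial_e\sigma_j|,\\
\cE_j\ge|\partial_e\sigma_j'|^2-o(1)|\partial_e\sigma_j|^2 ,
\end{gathered}
\end{equation}
where $o(1)$ denotes numbers tending to zero as $j\to\infty$. We take $j$ so large that $|\sigma_j|\ge\frac12$ and $\frac12\le\partial_nv_j\le2$ on $A_j$. By Lemma~\ref{compact}, we may pass to a subsequence along which $v_j\to v\in\V$, and $\sigma_j\to\sigma=\h(Dv)$ weakly in $W^{1,2}_{\loc}$ and strongly in $L^2_{\loc}$.

\subsection{The thick regime}

\begin{lemma}\label{thick}
If $\vartheta_0>0$, there are $v\in\V$ and $t\in\R$ such that $\h(Dv)$ has trace $e_n$ on $\{x_n=t\}$.
\end{lemma}

\begin{proof}
Let $\eps_j=\exp(-j)$ and $\tau_j=\frac12\eps_j^2$. Choose $v_j\in\V$ with $|A_{\tau_j}(v_j)\cap B_1|\ge\vartheta_0/2$. We apply \eqref{cacc} with $G(s)=(m+\tau_j-s)^{-1}$ for $s\le m$, extended affinely to a $C^1$-function. Since $G^2=G'$ on $(-\infty,m]$, we get
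\begin{equation}\label{log}
\int_{B_R}\frac{|\partial_e\sigma_j|^2}{(m+\tau_j-\partial_ev_j)^2}\dx\le CR^{n-2}.
\end{equation}
Fix $\beta\in C^1(\R,[0,1])$ with $\beta=0$ on $(-\infty,1]$ and $\beta=1$ on $[2,\infty)$. Set
\[
W_j(s)=\beta\big(-j^{-1}\log(m+\tau_j-s)\big)\quad\text{for }s\le m,\qquad W_j(s)=1\quad\text{for }s>m .
\]
The function $w_j=W_j(\partial_ev_j)$ vanishes outside $A_j$ and equals one on $A_{\tau_j}(v_j)$. Along a subsequence it converges weakly$^*$ in $L^\infty(\R^n)$ to some $w\ge0$, with $\int_{B_1}w\dx\ge\vartheta_0/2$.

For $s\le m$ we have $|W_j'(s)|\le Cj^{-1}(m+\tau_j-s)^{-1}$. Thus \eqref{chainrule}, \eqref{cap} and \eqref{log} show that $\int w_jD'\psi\dx\to0$ for each $\psi\in C_0^\infty(\R^n)$. Hence $w$ depends only on $x_n$. Moreover, $w_j(\sigma_j-e_n)\to0$ in $L^\infty$, so $w(\sigma-e_n)=0$. Therefore $\sigma=e_n$ almost everywhere on $\R^{n-1}\times T$, for a set $T\subset\R$ of positive measure. Almost every $t\in T$ has the required property.
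\end{proof}

\subsection{The thin regime}

\begin{lemma}\label{thin}
The conclusion of Lemma~\ref{thick} also holds if $\vartheta_0=0$.
\end{lemma}

\begin{proof}
\textbf{Step 1: Normalized truncations.} For $j\ge3$ let $\eps_j=1/j$ and
\[
W_j(s)=c_j\,(s-m+\eps_j)_+^{\,j},
\]
where $c_j>0$ is chosen so that $\sup_{v\in\V}\int_{B_1}W_j(\partial_ev)\dx=1$. This is possible because $\vartheta(\eps_j)>0$. Choose $v_j\in\V$ for which the integral is at least $\frac12$, and put
\[
w_j=W_j(\partial_ev_j),\qquad J_j=W_j'(\partial_ev_j)\,\partial_e\sigma_j,\qquad Q_j=W_j''(\partial_ev_j)\,|\partial_e\sigma_j|^2 .
\]
As usual, $J_j'$ denotes the first $n-1$ components of $J_j$. We have
\begin{equation}\label{power}
(W_j')^2=\tfrac{j}{j-1}W_jW_j'' ,
\end{equation}
and so $|J_j|^2\le2w_jQ_j$. Dilation invariance and \eqref{cacc} with $G=W_j'$ give, for all $R>0$,
\begin{equation}\label{bounds}
\int_{B_R}w_j\dx\le R^n,\qquad\int_{B_R}Q_j\dx\le CR^{n-2},\qquad\int_{B_R}|J_j|\dx\le CR^{n-1}.
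\end{equation}
Along a subsequence, $w_j\dx$ converges weakly$^*$ to a Radon measure $\mu$ with $\mu(\overline B_1)\ge\frac12$. By \eqref{chainrule}, \eqref{cap} and \eqref{bounds},
\begin{equation}\label{tangential}
\int J_j'\,\psi\dx\to-\int D'\psi\dd\mu\qquad\text{for all }\psi\in C_0^\infty(\R^n).
\end{equation}

\textbf{Step 2: The mass lies on few level sets.} Fix $R>0$. We claim that there are open sets $T_j\subset\R$ such that
\begin{equation}\label{concentration}
|T_j|\to0,\qquad\int_{B_R\cap\{v_j\notin T_j\}}\big(w_j+|J_j|\big)\dx\to0 .
\end{equation}
By \eqref{bounds} and $|J_j|^2\le2w_jQ_j$, it suffices to treat $w_j$. Let $\chi\in C_0^\infty(B_{2R},[0,1])$ equal one on $B_R$. The Lipschitz map $\pi_j(x)=(x',v_j(x))$ has Jacobian determinant $\partial_nv_j$, which lies in $[\frac12,2]$ on $A_j$. Define
\[
\lambda_j(y)=\sum_{x\in\pi_j^{-1}(y)}\chi(x)w_j(x).
\]
This function has compact support. By the area formula, for bounded Borel functions $\Psi$,
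\begin{equation}\label{area}
\int\lambda_j\Psi\dd y=\int\chi w_j\,\partial_nv_j\,(\Psi\circ\pi_j)\dx .
\end{equation}
The area formula also gives
\[
|\{\lambda_j>0\}|\le2|A_j\cap B_{2R}|\le2(2R)^n\vartheta(\eps_j)\eqqcolon\delta_j^2 ,
\]
where $\delta_j>0$. Since $\vartheta_0=0$, we have $\delta_j\to0$.

For smooth $\Psi$, the identity $X_jv_j=0$ gives $X_j(\Psi\circ\pi_j)=\partial_nv_j\,(D'\Psi)\circ\pi_j$. Hence \eqref{area} and \eqref{chainrule} yield
\[
\int\lambda_jD'\Psi\dd y=-\int\big(W_j'(\partial_ev_j)\,b_j\,\chi+w_jX_j\chi\big)(\Psi\circ\pi_j)\dx .
\]
The first factor on the right vanishes outside $A_j$, and it is bounded in $L^1$ by \eqref{cap} and \eqref{bounds}. Using the area formula once more, we conclude that $D'\lambda_j\in L^1(\R^n)$, with norm at most $C(R)$. For almost every $s$, the Sobolev inequality in $W^{1,1}(\R^{n-1})$ then gives
\[
\int\lambda_j(y',s)\dd y'\le C\,\big|\{\lambda_j(\cdot,s)>0\}\big|^{\frac1{n-1}}\int|D'\lambda_j(y',s)|\dd y' .
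\]
This is also valid for $n=2$. The set of $s$ with $|\{\lambda_j(\cdot,s)>0\}|>\delta_j$ has measure at most $\delta_j$. Let $T_j$ be an open set containing it, with $|T_j|\le2\delta_j$. By \eqref{area},
\[
\frac12\int_{B_R\cap\{v_j\notin T_j\}}w_j\dx\le\int_{\R^{n-1}\times(\R\setminus T_j)}\lambda_j\dd y\le C(R)\,\delta_j^{\frac1{n-1}} .
\]
This proves \eqref{concentration}.

\textbf{Step 3: Removal of the normal flux.} We claim that
\begin{equation}\label{limitineq}
\int\big(\Delta'\psi+2\langle Y,D'\psi\rangle+|Y|^2\psi\big)\dd\mu\ge0
\end{equation}
for all $Y\in\R^{n-1}$ and all non-negative $\psi\in C_0^\infty(\R^n)$. Choose $R$ such that $\psi$ is supported in $B_R$, and let $T_j$ be as in Step~2. Set
\[
\theta_j(s)=|T_j\cap(-\infty,s)|,\qquad\psi_j(x)=\psi\big(x-\theta_j(v_j(x))\,e_n\big).
\]
The function $\theta_j$ is $1$-Lipschitz, satisfies $\theta_j'=1$ on $T_j$, and tends to zero uniformly. Thus the $\psi_j$ are non-negative, uniformly Lipschitz, supported in $B_R$ for large $j$, and converge uniformly to $\psi$. Almost everywhere on $A_j\cap\{v_j\in T_j\}$,
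\[
D\psi_j=D\psi-\partial_n\psi\,Dv_j+o(1)=(D'\psi,0)+o(1),
\]
with uniform errors. Together with \eqref{bounds} and \eqref{concentration}, this gives
\begin{equation}\label{noflux}
\int\langle J_j,D\psi_j\rangle\dx=\int\langle J_j',D'\psi\rangle\dx+o(1).
\end{equation}
On the other hand, \eqref{cap}, \eqref{power} and Young's inequality imply
\[
W_j''(\partial_ev_j)\,\cE_j\ge2\langle Y,J_j'\rangle-\tfrac{j}{j-1}|Y|^2w_j-o(1)Q_j .
\]
We insert this and \eqref{noflux} into \eqref{subsol}, with $G=W_j'$ and the test function $\psi_j$. In view of \eqref{bounds}, we obtain
\[
\int\big(2\langle Y,J_j'\rangle-|Y|^2w_j\big)\psi\dx+\int\langle J_j',D'\psi\rangle\dx\le o(1).
\]
Now \eqref{limitineq} follows from \eqref{tangential}.

\textbf{Step 4: Conclusion.} Let $t$ be the last coordinate of a point in the support of $\mu$, and let $\tau\in(0,1)$. Choose a non-negative $\zeta\in C_0^\infty((t-\tau,t+\tau))$ with $\zeta(t)>0$, and put
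\[
\Phi_j(x')=\int w_j\,\partial_nv_j\,\zeta(x_n)\dd x_n .
\]
For $\phi\in C_0^\infty(\R^{n-1})$, identity \eqref{chainrule} with $\psi=\phi(x')\zeta(x_n)$ reads
\[
\int\Phi_jD'\phi\dx'=-\int\big(W_j'(\partial_ev_j)\,b_j\,\zeta-w_j\,\partial_n\zeta\,D'v_j\big)\phi\dx .
\]
By \eqref{cap} and \eqref{bounds}, the sequence $\Phi_j$ is bounded in $W^{1,1}_{\loc}(\R^{n-1})$. It therefore converges strongly in $L^1_{\loc}$ to the function $\Phi\ge0$ determined by
\[
\int\Phi\phi\dx'=\int\phi(x')\zeta(x_n)\dd\mu .
\]
By the choice of $t$, this function is not zero almost everywhere. By \eqref{limitineq} and Lemma~\ref{logsub}, it is positive almost everywhere. Consequently,
\[
|B_R'\cap\{\Phi_j=0\}|\to0\qquad\text{for each }R>0 .
\]
If $\Phi_j(x')>0$, the segment $\{x'\}\times(t-\tau,t+\tau)$ meets $A_j$ in a set of positive length. Recall that $|\sigma_j-e_n|\le o(1)$ almost everywhere on $A_j$, and that the $\sigma_j$ are uniformly bounded. Thus \eqref{trace} and \eqref{h1} give
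\[
\int_{B_R'}|\sigma_j(x',t)-e_n|\dx'\le o(1)+C(R)\sqrt\tau ,
\]
where $C(R)$ does not depend on $j$ or $\tau$. We let $j\to\infty$, using the weak continuity of the trace, and then $\tau\downarrow0$. It follows that $\sigma(\cdot,t)=e_n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{plane}]
Let $v$ and $t$ be given by Lemma~\ref{thick} or Lemma~\ref{thin}. The stress of the dilation $v_r\in\V$ has trace $e_n$ on $\{x_n=t/r\}$. By \eqref{trace} and \eqref{h1}, its trace on $\{x_n=0\}$ converges to $e_n$ in $L^1_{\loc}$ as $r\to\infty$. By Lemma~\ref{compact}, any limit point of $v_r$ has the required property.
\end{proof}

\section{A counterexample}\label{sec:example}

Following the method of \cite{Mooney}, we first choose a one-homogeneous function and then read off the integrand. Near $\{x_n=0\}$, its deviation from a linear function resembles Giaquinta's example for anisotropic functionals \cite{Giaquinta}.

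\begin{proof}[Proof of Theorem~\ref{example}]
It suffices to treat $n=5$, since further variables may be added. We write $x=r(\omega\cos\theta,\sin\theta)$ with $\omega\in S^3$ and $|\theta|\le\frac\pi2$, and denote the corresponding unit vectors by $e_r$ and $e_\theta$.

\textbf{Step 1: The profiles.} Let $\alpha(\theta)=\theta+\theta^2/10$, and define $\theta_0\in(0,\frac\pi2)$ by $\alpha(\theta_0)=\frac\pi2$. On $[0,\theta_0)$ set
\[
N=(4-\alpha')\tan\alpha-3\tan\theta,
\]
\[
\rho(\theta)=\exp\Big(-\int_0^\theta N(s)\dd s\Big),\qquad g(\theta)=\exp\Big(\int_\theta^{\theta_0}\frac s5\cot\alpha(s)\dd s\Big).
\]
We have $\theta^2/10<\frac14$ and $\sin\alpha\le\frac65\theta$. Hence, for $0<\theta<\theta_0$,
\[
N\cos\alpha\cos\theta=3\sin\frac{\theta^2}{10}-\frac\theta5\sin\alpha\cos\theta\ge\frac{27}{100}\theta^2-\frac{24}{100}\theta^2>0 .
\]
Since $\alpha'(\theta_0)=1+\theta_0/5<\frac43$, we also have
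\[
N(\theta)=\frac{\kappa}{\theta_0-\theta}+O(1)\quad\text{as }\theta\uparrow\theta_0,\qquad\text{where}\quad\kappa=\frac4{\alpha'(\theta_0)}-1>2 .
\]
Thus $\rho$ decreases strictly from $1$ to $0$, with $\rho=O((\theta_0-\theta)^\kappa)$. Likewise, $g$ decreases strictly from the finite value $M\coloneqq g(0)$ to $1$.

\textbf{Step 2: The integrand.} Define $a$ by
\[
a=0\ \text{ on }[0,1],\qquad a(g(\theta))=\rho(\theta)\ \text{ for }0\le\theta<\theta_0,\qquad a(s)=1+(s-M)^2\ \text{ for }s\ge M .
\]
This function is continuous, and for $0<\theta<\theta_0$,
\[
a'(g(\theta))=\frac{\rho'}{g'}=\frac{5\rho N\tan\alpha}{\theta g}>0 .
\]
The last expression tends to zero as $\theta\downarrow0$, because $N(0)=0$. It is $O((\theta_0-\theta)^{\kappa-2})$ as $\theta\uparrow\theta_0$. Hence $a\in C^1([0,\infty))$, and $a$ has the stated properties.

\textbf{Step 3: The solution.} Let
\[
u(x)=\begin{cases}
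Mx_5&\text{if }\theta\le0,\\
r\,g(\theta)\sin\alpha(\theta)&\text{if }0<\theta<\theta_0,\\
|x|&\text{if }\theta\ge\theta_0 .
\end{cases}
\]
By the definition of $g$, we have $(g\sin\alpha)'=g\cos\alpha$. In the middle region it follows that
\[
Du=g\nu,\qquad\sigma=\rho\nu,\qquad\text{where}\quad\nu=\sin\alpha\,e_r+\cos\alpha\,e_\theta .
\]
In the first region $\sigma=e_5$, and in the third $\sigma=0$. Thus $u$ is Lipschitz, and $\sigma$ is bounded and continuous away from the origin. In the middle region,
\[
r\divv\sigma=4\rho\sin\alpha+(\rho\cos\alpha)'-3\rho\cos\alpha\tan\theta=(\rho'+N\rho)\cos\alpha=0 .
\]
Since $\sigma$ is continuous across both interfaces, $\divv\sigma=0$ weakly in $\R^5\setminus\{0\}$. As $\sigma$ is bounded, this extends to $\R^5$. Finally, $\sigma$ is zero-homogeneous and takes both values $e_5$ and $0$ on open cones. It is therefore discontinuous at the origin, and so is $(|Du|-1)_+$.
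\end{proof}

\end{document}
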